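\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{thmd}{Theorem~D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\ch{\textsf{\textup{CH}}}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\oga{\textsf{\textup{OGA}}}
\newcommand\s{\subseteq}
\newcommand\lex{<_{\mathrm{lex}}}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{Pr}
\DeclareMathOperator{\cf}{cf}

\begin{document}
\title[Simultaneous splitting]{Simultaneous splitting: \\ Chain conditions, open graphs \\ and entangled orders}
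\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Three classical consequences of forcing axioms are the productivity of the
  countable chain condition, the Open Graph Axiom, and Baumgartner's axiom
  that all $\aleph_1$-dense sets of reals are isomorphic. We prove that their
  analogues one cardinal higher are each incompatible with $\ch$.
  In particular, $\ch$ is equivalent to the existence of a countably closed
  $\aleph_2$-cc poset whose square is not $\aleph_2$-cc. We also show that $\ch$
  yields an entangled linear order of size $\aleph_2$. The analogues of the Open Graph
  Axiom and of Baumgartner's axiom are refuted at every uncountable
  $\lambda=\lambda^{<\lambda}$. These results come from one coloring theorem
  for the tree ${}^{<\lambda}\lambda$, which requires no assumption on
  $2^\lambda$, on squares, or on stationary reflection.
\end{abstract}

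\maketitle

\section{Introduction}

Under Martin's Axiom and the failure of $\ch$, the product of two ccc posets is ccc.
If $\aleph_0$ is replaced by an uncountable cardinal $\lambda=\lambda^{<\lambda}$,
then finite conditions are replaced by conditions of size less than $\lambda$, and
one arrives at the following question. \emph{Is it consistent that the product of any two
$\lambda$-closed $\lambda^+$-cc posets is $\lambda^+$-cc?} The first case concerns
countably closed $\aleph_2$-cc posets in a model of $\ch$.

Counterexamples to productivity are usually obtained from the following principle.

\begin{defn}[Shelah]\label{def_pr1}
  $\pr_1(\kappa,\kappa,\theta,\chi)$ holds if there is $c:[\kappa]^2\rightarrow\theta$
  with the following property. Given $\sigma<\chi$, a color $\tau<\theta$, and
  $\kappa$-many pairwise disjoint subsets of $\kappa$ of size $\sigma$, there
  are two of these sets, $a<b$, such that $c$ has constant value $\tau$ on $a\times b$.
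\end{defn}

For regular uncountable $\lambda$, work of Shelah \cite{Sh572} and Rinot \cite{Rin}
gives $\pr_1(\lambda^+,\lambda^+,\lambda^+,\chi)$ in $\zfc$ for all regular $\chi<\lambda$.
The resulting posets are only $\chi$-closed, and at $\aleph_2$ they consist of finite
conditions. The question above calls for $\chi=\lambda$. This instance is known
under various additional hypotheses, among them $2^\lambda=\lambda^+$ (by the argument of Galvin \cite{Gal}),
a non-reflecting stationary subset of $\lambda^+$ consisting of ordinals of cofinality
less than $\lambda$ (Shelah \cite{Sh1163}), and $\square(\lambda^+)$ (Rinot and Zhang \cite{RZ}).

Lambie-Hanson and Rinot \cite{LHR1} showed that no additional hypothesis is needed
for \emph{infinite} products. From their principle $\U(\lambda^+,\lambda^+,\omega,\lambda)$
they obtained, for $\lambda=\lambda^{<\lambda}$, a $\lambda$-directed closed poset with precaliber $\lambda^+$ whose
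$\omega^{\mathrm{th}}$ power is not $\lambda^+$-cc (see also \cite{LHR3}). Their paper also contains
a theorem of Inamdar which, like an earlier one of Shelah and Stanley \cite{SS},
refutes a natural higher version of Martin's Axiom. These results do not address finite products.
They also leave open the possibility that the best-known \emph{consequences} of forcing
axioms can be lifted to $\lambda$, one at a time.

Here we answer the question negatively for every uncountable $\lambda=\lambda^{<\lambda}$ that is
not measurable, and we refute the higher forms of two other such consequences.
Our tool is the following principle. In it, $x\wedge y$ is the longest common initial segment of
$x$ and $y$, and sequences are called disjoint if their ranges are.

\begin{defn}\label{def_sp}
  The \emph{simultaneous splitting} principle $\Sp(\lambda,\theta)$ holds if there are a set
  $X\s{}^\lambda\lambda$ of size $\lambda^+$ and a coloring $c:{}^{<\lambda}\lambda\rightarrow\theta$
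  with the following property. Whenever $0<\sigma<\lambda$, $\tau<\theta$, and $\mathcal A\s{}^\sigma X$
  is a pairwise disjoint family of size $\lambda^+$, there are $a,b\in\mathcal A$ such that
  \[
    a(\zeta)\lex b(\zeta)\quad\text{and}\quad c(a(\zeta)\wedge b(\zeta))=\tau
    \qquad\text{for all }\zeta<\sigma.
  \]
\end{defn}

\begin{remark}
  Unlike Definition~\ref{def_pr1}, this says nothing about the pairs $(a(\zeta),b(\zeta'))$ with
  $\zeta\neq\zeta'$. In applications, those pairs are handled by the fact that the color of a pair
  depends only on its meet. Note also that the case $\theta=1$ has content: it says that $X$
  is a higher analogue of an \emph{increasing set} in the sense of Avraham and Shelah \cite{AS}.
\end{remark}

\subsection{Summary of results}

We begin with the coloring theorem.

\begin{thma}
  Let $\lambda=\lambda^{<\lambda}$ be uncountable. Then:
  \begin{enumerate}
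    \item $\Sp(\lambda,1)$ holds;
    \item if $\lambda$ is not measurable, then $\Sp(\lambda,\omega)$ holds;
    \item if $\lambda$ is a successor cardinal, then $\Sp(\lambda,\lambda)$ holds.
  \end{enumerate}
\end{thma}

\begin{proof}
  See Corollary~\ref{main_cor}, where the hypotheses of (2) and (3) are weakened further.
\end{proof}

\begin{thmb}
  Let $\lambda=\lambda^{<\lambda}$ be uncountable and not measurable. For every positive integer $n$,
  there is a well-met, $\lambda$-directed closed poset $\mathbb P$ such that
  $\mathbb P^n$ is $\lambda^+$-cc and $\mathbb P^{n+1}$ is not.

  Moreover, $\ch$ holds if and only if some countably closed $\aleph_2$-cc poset has a square
  that is not $\aleph_2$-cc.
\end{thmb}

\begin{proof}
  Combine Theorem~A, Theorem~\ref{powers} and Proposition~\ref{arithmetic}.
\end{proof}

Give ${}^\lambda\lambda$ the topology in which a basic open set consists of all extensions of some
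$t\in{}^{<\lambda}\lambda$. Let $\oga_\lambda$ state that, for every open graph on a subspace $Y$
of ${}^\lambda\lambda$, either there is a clique of size $\lambda^+$, or $Y$ is the union of $\lambda$-many independent sets.
Thus $\oga_\omega$ is Todorcevic's Open Graph Axiom \cite{To89}. For uncountable $\lambda$, its restriction
to definable sets is consistent relative to an inaccessible cardinal above $\lambda$; see Schlicht and Szir\'aki \cite{SchSz}.
To our knowledge, the consistency of the full statement has been open.

Next, for $\lambda=\lambda^{<\lambda}$, let $\mathbb Q_\lambda$ be the saturated dense linear order without endpoints of size $\lambda$,
and let $\mathbb R_\lambda$ be its Dedekind completion. A subset of $\mathbb R_\lambda$ is \emph{$\lambda^+$-dense}
if it has exactly $\lambda^+$ points in each nonempty open interval.
For $\lambda=\omega$, Baumgartner \cite{Bau} proved it consistent that all such sets are order-isomorphic.

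\begin{thmc}
  Let $\lambda$ be any regular uncountable cardinal. Then:
  \begin{enumerate}
    \item $\oga_\lambda$ is false;
    \item if $\lambda^{<\lambda}=\lambda$, then there are two $\lambda^+$-dense subsets of $\mathbb R_\lambda$
      such that no linear order of size $\lambda^+$ embeds into both.
  \end{enumerate}
\end{thmc}

\begin{proof}
  Combine Theorem~A(1) with Theorems \ref{oga} and \ref{baumgartner}. The case
  $\lambda^{<\lambda}>\lambda$ of (1) is in Proposition~\ref{arithmetic}.
\end{proof}

Our last application concerns entangled linear orders (Definition~\ref{def_ent}).
For $\lambda=\lambda^{<\lambda}$, the diagonal constructions of Todorcevic \cite{To85}
and of Bonnet and Shelah \cite{BS} give such orders of size $\cf(2^\lambda)$, and
Shelah \cite{Sh462} obtains others by means of pcf theory. We obtain one of size $\lambda^+$,
whatever the value of $2^\lambda$.

\begin{thmd}
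  If $\lambda=\lambda^{<\lambda}$ is a successor cardinal, then there is a $\lambda$-entangled linear order
  of size $\lambda^+$ with a dense subset of size $\lambda$. In particular, $\ch$ implies that there is an
  $\aleph_1$-entangled linear order of size $\aleph_2$.
\end{thmd}

\begin{proof}
  Combine Theorem~A(3) with Theorem~\ref{entangled}.
\end{proof}

The proof of Theorem~A has two parts. A well-foundedness argument first produces $\lambda^+$-many
functions on $\lambda$ whose first differences cannot all be anticipated by any other such family.
Arguments of this kind go back to Devlin and Shelah \cite{DS} and to Shelah's theorem on the failure
of uniformization at $\aleph_2$ \cite[Appendix, \S3]{PIF}. We then use Todorcevic's function $\rho$ to record,
inside each function, all of the earlier ones. As a result, a single first difference is witnessed by all
coordinates of a pair of long sequences at once. The colors come from an ideal modeled on
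Todorcevic's filter $\mathcal U(T)$ of a Lipschitz tree \cite{To07}. That filter is an ultrafilter under $\mathsf{MA}_{\aleph_1}$.
Our ideal is $\lambda$-complete, so it can be prime only if $\lambda$ is measurable.

\subsection{Structure of the paper}

Section~\ref{prelim} collects some elementary lemmas. Section~\ref{applications} derives
the applications from $\Sp(\lambda,\theta)$. The arguments there adapt ones that are familiar for $\lambda=\omega$
from \cite{AS,Gal,To85,To89}. Section~\ref{construction} contains the proof of Theorem~A and does not depend on
Section~\ref{applications}. Section~\ref{concluding} lists what is left open.

\subsection{Notation and conventions}

Except in Proposition~\ref{arithmetic}, $\lambda$ is an uncountable cardinal with $\lambda^{<\lambda}=\lambda$,
so that $\lambda$ is regular. We write $\kappa:=\lambda^+$, and we call a set \emph{large} if it has size $\kappa$.
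The letter $\theta$ denotes a nonzero cardinal $\le\lambda$, possibly finite.
By merging colors, $\Sp(\lambda,\theta)$ implies $\Sp(\lambda,\theta')$ for $0<\theta'\le\theta$.

For functions $x,y$ with domain $\lambda$, let $\Delta(x,y)$ be the least $i$ with $x(i)\neq y(i)$,
or $\lambda$ if $x=y$. Thus $x\wedge y=x\restriction\Delta(x,y)$.
We identify $[\kappa]^2$ with the set of pairs $(\alpha,\beta)$ such that $\alpha<\beta<\kappa$.
The collection $H_\lambda$ of sets of hereditary cardinality less than $\lambda$ has size $\lambda$
and is closed under sequences of length less than $\lambda$.

A poset is \emph{$\lambda$-closed} (\emph{$\lambda$-directed closed}) if its decreasing sequences (directed subsets)
of size less than $\lambda$ have lower bounds. It is \emph{well-met} if any two compatible conditions have an infimum.
Products have full support. Ideals and filters are proper, and a set is \emph{positive} for an ideal if it does not belong to it.

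\section{Preliminary results}\label{prelim}

We first check that the assumption $\lambda^{<\lambda}=\lambda$ excludes only degenerate cases.

\begin{prop}\label{arithmetic}
  Suppose that $\lambda$ is regular and $\lambda^{<\lambda}>\lambda$. Then:
  \begin{enumerate}
    \item the product of two $\lambda$-closed $\lambda^+$-cc posets is $\lambda^+$-cc;
    \item $\oga_\lambda$ is false.
  \end{enumerate}
\end{prop}

\begin{proof}
  As $\lambda$ is regular, there is a cardinal $\mu<\lambda$ with $2^\mu>\lambda$.

  (1) Call a condition an \emph{atom} if its extensions are pairwise compatible. In a $\lambda$-closed poset,
  below a condition that no atom extends, one can build a splitting tree of conditions indexed by ${}^{\le\mu}2$.
  Its top level is an antichain of size $2^\mu$. Hence, in each of the two given posets, the atoms are dense, and there
  is a maximal antichain consisting of at most $\lambda$ atoms. Among $\lambda^+$-many conditions in the product,
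  two are compatible with the same pair of atoms, and these two are compatible with each other.

  (2) The space ${}^\lambda\lambda$ has a discrete subspace of size $\lambda^+$, and every graph on that subspace is open.
  By Sierpi\'nski's relation $\lambda^+\nrightarrow(\lambda^+)^2_2$, one such graph has neither a clique nor
  an independent set of size $\lambda^+$.
\end{proof}

\begin{lemma}\label{thinning}
  Suppose that $\sigma<\lambda$ and that $a_\alpha:\sigma\rightarrow{}^\lambda\lambda$ is injective for each $\alpha<\kappa$.
  Then there are a large $S\s\kappa$, an ordinal $j<\lambda$, and pairwise distinct $t_\zeta\in{}^j\lambda$ $(\zeta<\sigma)$ such that
  $a_\alpha(\zeta)\restriction j=t_\zeta$ for all $\alpha\in S$ and $\zeta<\sigma$.
\end{lemma}

\begin{proof}
  By regularity, for each $\alpha$ there is $j_\alpha<\lambda$ such that
  $\langle a_\alpha(\zeta)\restriction j_\alpha\mid\zeta<\sigma\rangle$ is injective.
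  There are only $\lambda$ possibilities for $j_\alpha$ and this sequence.
\end{proof}

\subsection{Tree orders}

Given a linear order $\prec_t$ of $\lambda$ for each $t\in{}^{<\lambda}\lambda$, we obtain a linear order
of ${}^\lambda\lambda$ by declaring, for distinct $x,y$, that
\[
  x\lhd y\iff x(\Delta(x,y))\prec_{x\wedge y}y(\Delta(x,y)).
\]
We call such an order a \emph{tree order}. Both $\lex$ and its reverse are tree orders.

\begin{lemma}\label{treeorders}
  Let $\lhd$ be a tree order, and let $X\s{}^\lambda\lambda$ be large.
  \begin{enumerate}
    \item Some $D\s X$ of size $\lambda$ meets every nonempty open interval of $(X,\lhd)$.
    \item For all $q<q'$ in $\mathbb Q_\lambda$, some large suborder of $(X,\lhd)$ embeds into the interval $[q,q']$ of $\mathbb R_\lambda$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) For each $t\in{}^{<\lambda}\lambda$ that has an extension in $X$, put one such extension into $D$.
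  If $z$ lies in an open interval, then so does every member of $X$ that shares a long enough initial segment with $z$.

  (2) By saturation, there is an order-preserving $e:D\rightarrow\mathbb Q_\lambda\cap(q,q')$. The map
  $x\mapsto\sup(\{q\}\cup\{e(d)\mid d\in D,\ d\lhd x\})$ is weakly increasing on $X$. If
  $x_0\lhd\dots\lhd x_4$, then $D$ meets both $(x_0,x_2)$ and $(x_2,x_4)$, so $x_0$ and $x_4$ have different images.
  The map is therefore finite-to-one, and hence injective on a large set.
\end{proof}

\subsection{Ideals}

Say that a regular uncountable cardinal $\mu$ \emph{carries a saturated ideal} if some $\mu$-complete ideal on $\mu$
contains all singletons and does not admit $\mu$-many pairwise disjoint positive sets.
By Ulam's theorem \cite{Ulam}, no successor cardinal carries a saturated ideal. By Solovay \cite{Sol}, a cardinal that
carries one is measurable in an inner model.

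\begin{lemma}\label{ideals}
  Let $\mathcal I$ be a $\lambda$-complete ideal on $\kappa$ that contains all bounded sets.
  Then $\kappa$ can be partitioned into $\theta$-many positive sets in each of the following cases:
  \begin{enumerate}
    \item $\theta=1$;
    \item $\theta=\omega$, and there is no uniform $\lambda$-complete ultrafilter on $\kappa$;
    \item $\theta=\lambda$, and $\lambda$ does not carry a saturated ideal.
  \end{enumerate}
\end{lemma}

\begin{proof}
  It suffices to find $\theta$-many pairwise disjoint positive sets. Case (1) is trivial.

  In Case (2), every positive set $S$ splits into two positive sets, since otherwise
  $\{Y\s\kappa\mid S\setminus Y\in\mathcal I\}$ would be a uniform $\lambda$-complete ultrafilter. Now split repeatedly.

  In Case (3), if $\mathcal I$ is $\kappa$-complete, then apply Ulam's theorem to $\kappa$.
  Otherwise, there are pairwise disjoint $S_\nu\in\mathcal I$ $(\nu<\lambda)$ whose union is positive. Then
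  $\{A\s\lambda\mid\bigcup_{\nu\in A}S_\nu\in\mathcal I\}$ is a $\lambda$-complete ideal on $\lambda$ containing all singletons.
  It admits $\lambda$-many pairwise disjoint positive sets, and hence so does $\mathcal I$.
\end{proof}

\section{Chain conditions and consequences of forcing axioms}\label{applications}

\subsection{Finite productivity}

Suppose that $X$ and $c$ witness $\Sp(\lambda,\theta)$. For $T\s\theta$, let
\[
  \mathbb P_T:=\{p\in[X]^{<\lambda}\mid c(x\wedge y)\in T\text{ for all distinct }x,y\in p\},
\]
ordered by reverse inclusion. This poset is well-met and $\lambda$-directed closed, with infima given by unions.

\begin{lemma}\label{products}
  Let $\langle T_\eta\mid\eta<\nu\rangle$ be a nonempty sequence of subsets of $\theta$.
  \begin{enumerate}
    \item If $\bigcap_{\eta<\nu}T_\eta=\emptyset$, then $\prod_{\eta<\nu}\mathbb P_{T_\eta}$ is not $\kappa$-cc.
    \item If $\bigcap_{\eta<\nu}T_\eta\neq\emptyset$ and $\nu<\lambda$, then $\prod_{\eta<\nu}\mathbb P_{T_\eta}$ is $\kappa$-cc.
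  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) For $x\in X$, consider the condition with constant value $\{x\}$. If $x\neq y$, then $c(x\wedge y)\notin T_\eta$ for some $\eta$.
  So these conditions form a large antichain.

  (2) Fix $\tau\in\bigcap_{\eta<\nu}T_\eta$, and let $\langle p_\alpha\mid\alpha<\kappa\rangle$ be a sequence of conditions.
  Let $a_\alpha$ be an injective enumeration of $\bigcup_{\eta<\nu}p_\alpha(\eta)$, which is a set of size less than $\lambda$.
  By $\lambda^{<\lambda}=\lambda$, the $\Delta$-system lemma and Lemma~\ref{thinning}, we may thin out so that:
  \begin{itemize}
    \item all $a_\alpha$ have the same domain $\sigma$;
    \item for some $R\s\sigma$, the sequence $a_\alpha\restriction R$ is independent of $\alpha$, and the sequences
      $a_\alpha\restriction(\sigma\setminus R)$ are pairwise disjoint;
    \item for each $\eta<\nu$, the set $E_\eta:=\{\zeta<\sigma\mid a_\alpha(\zeta)\in p_\alpha(\eta)\}$ is independent of $\alpha$;
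    \item there are pairwise distinct $t_\zeta$ $(\zeta<\sigma)$, all of the same length, such that $a_\alpha(\zeta)$ extends $t_\zeta$ for all $\alpha$ and $\zeta$.
  \end{itemize}
  If $R=\sigma$, then the conditions are all equal. Otherwise, $\Sp(\lambda,\theta)$ provides $\alpha\neq\beta$ such that
  $c(a_\alpha(\zeta)\wedge a_\beta(\zeta))=\tau$ for all $\zeta\in\sigma\setminus R$.

  We check that $p_\alpha(\eta)\cup p_\beta(\eta)\in\mathbb P_{T_\eta}$ for every $\eta<\nu$. Let $\zeta,\zeta'\in E_\eta$ be such that
  $a_\alpha(\zeta)\neq a_\beta(\zeta')$. If $\zeta=\zeta'$, then $\zeta\notin R$, so the meet of these two points has color $\tau\in T_\eta$.
  If $\zeta\neq\zeta'$, then
  \[
    a_\alpha(\zeta)\wedge a_\beta(\zeta')=t_\zeta\wedge t_{\zeta'}=a_\alpha(\zeta)\wedge a_\alpha(\zeta'),
  \]
  and the color of this node is in $T_\eta$ because $p_\alpha(\eta)$ is a condition.
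\end{proof}

\begin{thm}\label{powers}
  Suppose that $\theta\ge2$ and $\Sp(\lambda,\theta)$ holds. Then there is a well-met, $\lambda$-directed closed poset $\mathbb P$
  such that $\mathbb P^\nu$ is $\kappa$-cc for every cardinal $\nu<\theta$, while $\mathbb P^\theta$ is not $\kappa$-cc.
\end{thm}

\begin{proof}
  Let $\mathbb P$ be the disjoint union of the posets $\mathbb P_{\theta\setminus\{\tau\}}$ for $\tau<\theta$, with a new greatest element added.
  By Lemma~\ref{products}(1), $\mathbb P^\theta$ is not $\kappa$-cc.

  Now let $0<\nu<\theta$, and consider $\kappa$-many conditions in $\mathbb P^\nu$. After extending them, we may assume that none takes
  the new element as a value. As $\theta^\nu\le\lambda$, there is a sequence $\langle\tau_\eta\mid\eta<\nu\rangle$
  such that $\kappa$-many of them lie in $\prod_{\eta<\nu}\mathbb P_{\theta\setminus\{\tau_\eta\}}$.
  Since $\nu<\theta$, some color differs from every $\tau_\eta$, so Lemma~\ref{products}(2) applies.
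\end{proof}

\subsection{Open graphs and dense sets}

\begin{lemma}\label{nodecreasing}
  If $X$ witnesses $\Sp(\lambda,1)$, then no function from a large subset of $X$ to $X$ is strictly decreasing with respect to $\lex$.
\end{lemma}

\begin{proof}
  Suppose that $g$ is such a function. Each point of $X$ occurs in at most two of the pairs $\langle x,g(x)\rangle$, so
  a large family of these pairs is pairwise disjoint. Applying $\Sp(\lambda,1)$ to that family gives $x\lex y$ with $g(x)\lex g(y)$, a contradiction.
\end{proof}

\begin{thm}\label{oga}
  $\Sp(\lambda,1)$ implies that $\oga_\lambda$ is false.
\end{thm}

\begin{proof}
  Let $X$ be a witness. The space $X\times X$ is homeomorphic to a subspace of ${}^\lambda\lambda$.
  Join $(x,y)$ and $(x',y')$ by an edge whenever $x\lex x'$ and $y'\lex y$. This graph is open.
  A clique is the graph of a strictly decreasing function, so by Lemma~\ref{nodecreasing} no clique is large.

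  Suppose that $X\times X=\bigcup_{\nu<\lambda}Y_\nu$. For each $x\in X$, choose $\nu_x<\lambda$ and $y_x\lex z_x$
  such that both $(x,y_x)$ and $(x,z_x)$ belong to $Y_{\nu_x}$. Put $j_x:=\Delta(y_x,z_x)+1$.
  There are only $\lambda$ possibilities for $(\nu_x,y_x\restriction j_x,z_x\restriction j_x)$, so two points $x\lex x'$ give the same triple.
  Then $y_{x'}\lex z_x$, so $(x,z_x)$ and $(x',y_{x'})$ form an edge inside $Y_{\nu_x}$. Thus the sets $Y_\nu$ are not all independent.
\end{proof}

\begin{thm}\label{baumgartner}
  $\Sp(\lambda,1)$ implies that there are $\lambda^+$-dense sets $A,B\s\mathbb R_\lambda$ such that no large suborder of $A$ embeds into $B$.
\end{thm}

\begin{proof}
  Let $X$ be a witness. For all $q<q'$ in $\mathbb Q_\lambda$, use Lemma~\ref{treeorders}(2) to choose large sets
  $A_{q,q'},B_{q,q'}\s[q,q']$ such that $A_{q,q'}$ is isomorphic to a suborder of $(X,\lex)$ and $B_{q,q'}$ is isomorphic to a suborder of its reverse.
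  Let $A$ be the union of the sets $A_{q,q'}$, and let $B$ be the union of the sets $B_{q,q'}$. Both are $\lambda^+$-dense.

  An embedding of a large subset of $A$ into $B$ would map a large subset of a single $A_{q,q'}$ into a single $B_{r,r'}$.
  This would contradict Lemma~\ref{nodecreasing}.
\end{proof}

\subsection{Entangled orders}

\begin{defn}[cf.~\cite{AS,Sh462}]\label{def_ent}
  A linear order $(L,\lhd)$ of size $\kappa$ is \emph{$\lambda$-entangled} if the following holds.
  Whenever $0<\sigma<\lambda$, $E\s\sigma$, and $\mathcal A\s{}^\sigma L$ is a large, pairwise disjoint family of injective sequences,
  there are distinct $a,b\in\mathcal A$ such that $\{\zeta<\sigma\mid a(\zeta)\lhd b(\zeta)\}=E$.
\end{defn}

\begin{thm}\label{entangled}
  If $X$ and $c$ witness $\Sp(\lambda,\lambda)$, then $(X,\lhd)$ is $\lambda$-entangled for some tree order $\lhd$.
  In particular, there is a $\lambda$-entangled order of size $\kappa$ with a dense subset of size $\lambda$.
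\end{thm}

\begin{proof}
  Let $\langle Z_\tau\mid\tau<\lambda\rangle$ list all subsets of ${}^{<\lambda}\lambda$ of size less than $\lambda$.
  If $t$ extends a member of $Z_{c(t)}$, let $\prec_t$ be the reverse of the usual order of $\lambda$. Otherwise, let $\prec_t$ be the usual order.
  Let $\lhd$ be the resulting tree order.

  Let $\sigma$, $E$ and $\mathcal A$ be as in Definition~\ref{def_ent}. By Lemma~\ref{thinning}, we may assume that there are pairwise distinct
  $t_\zeta$ $(\zeta<\sigma)$ of a common length such that $a(\zeta)$ extends $t_\zeta$ for all $a\in\mathcal A$ and $\zeta<\sigma$.
  Fix $\tau$ with $Z_\tau=\{t_\zeta\mid\zeta\in\sigma\setminus E\}$, and let $a,b\in\mathcal A$ be given by $\Sp(\lambda,\lambda)$ for the color $\tau$.

  For each $\zeta<\sigma$, the node $a(\zeta)\wedge b(\zeta)$ has color $\tau$ and extends $t_\zeta$. It therefore extends a member of $Z_\tau$
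  exactly when $\zeta\notin E$. As $a(\zeta)\lex b(\zeta)$, we conclude that $a(\zeta)\lhd b(\zeta)$ exactly when $\zeta\in E$.
  The last assertion follows from Lemma~\ref{treeorders}(1).
\end{proof}

Baumgartner's axiom implies that a single set of reals of size $\aleph_1$ embeds into all uncountable sets of reals.
Under $\ch$, the situation one cardinal higher is very different.

\begin{cor}
  Suppose that $\Sp(\lambda,\lambda)$ holds. Let $\mathcal B$ be a family of large linear orders such that every large linear order
  with a dense subset of size $\lambda$ contains a copy of a member of $\mathcal B$. Then $|\mathcal B|\ge\lambda^{++}$.
\end{cor}

\begin{proof}
  Let $(X,\lhd)$ be as in Theorem~\ref{entangled}. As $\kappa$ is regular, there are $\kappa^+$-many large subsets of $X$
  whose pairwise intersections have size at most $\lambda$. By Lemma~\ref{treeorders}(1), each contains a copy of a member of $\mathcal B$.
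  If two of them contained copies of the same member, then there would be an order-isomorphism $g$ between two disjoint large subsets of $X$.
  The pairs $\langle x,g(x)\rangle$ would then violate Definition~\ref{def_ent} for $\sigma=2$ and $E=\{0\}$.
\end{proof}

\section{Simultaneous splitting}\label{construction}

\subsection{A filter on pairs}

By a \emph{system} we mean a sequence $f=\langle f_\alpha\mid\alpha<\kappa\rangle$ of functions from $\lambda$ to $H_\lambda$.
It is \emph{injective} if these functions are pairwise distinct.

\begin{lemma}\label{minimal}
  There is an injective system $h$ such that, for every system $f$, some $(\alpha,\beta)\in[\kappa]^2$ satisfies
  \[
    0<\Delta(h_\alpha,h_\beta)\le\Delta(f_\alpha,f_\beta).
  \]
\end{lemma}

\begin{proof}
  Assume otherwise. We define injective systems $h^n$ by recursion on $n<\omega$, starting with an arbitrary injective system $h^0$.
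  Given $h^n$, let $f^n$ be a system showing that $h^n$ does not satisfy the lemma, and put
  $h^{n+1}_\alpha(j):=(h^n_\alpha(j),f^n_\alpha(j))$. Then, for all $(\alpha,\beta)\in[\kappa]^2$,
  \[
    \Delta(h^n_\alpha,h^n_\beta)>0\quad\Longrightarrow\quad\Delta(h^{n+1}_\alpha,h^{n+1}_\beta)<\Delta(h^n_\alpha,h^n_\beta).
  \]
  Since $\lambda^{\aleph_0}=\lambda<\kappa$, there are $\alpha<\beta<\kappa$ such that $h^n_\alpha(0)=h^n_\beta(0)$ for all $n<\omega$.
  For this pair, $\langle\Delta(h^n_\alpha,h^n_\beta)\mid n<\omega\rangle$ is a strictly decreasing sequence of ordinals, which is impossible.
\end{proof}

Fix such a system $h$ for the rest of the section, and write $i(\delta,\delta'):=\Delta(h_\delta,h_{\delta'})$.

\begin{defn}
  For a system $f$, a pair $(\delta,\delta')\in[\kappa]^2$ is \emph{$f$-close} if
  $0<i(\delta,\delta')\le\Delta(f_\delta,f_{\delta'})$. Let $\mathcal D$ consist of those subsets of $[\kappa]^2$ that, for some system $f$,
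  contain all $f$-close pairs. A statement holds for \emph{almost all pairs} if it holds on a member of $\mathcal D$.
\end{defn}

\begin{lemma}\label{filter}
  \begin{enumerate}
    \item $\mathcal D$ is a $\lambda$-complete filter on $[\kappa]^2$.
    \item For every $g:\kappa\rightarrow\lambda$, almost all pairs $(\delta,\delta')$ satisfy $g(\delta)<i(\delta,\delta')$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Lemma~\ref{minimal} says that $\emptyset\notin\mathcal D$. Given $\sigma<\lambda$ and systems $f^\zeta$ $(\zeta<\sigma)$,
  define a system $f$ by $f_\delta(j):=\langle f^\zeta_\delta(j)\mid\zeta<\sigma\rangle$. An $f$-close pair is $f^\zeta$-close for every $\zeta<\sigma$.

  (2) Let $f_\delta$ be the constant function with value $h_\delta\restriction(g(\delta)+1)$. If $(\delta,\delta')$ is $f$-close, then
  $f_\delta(0)=f_{\delta'}(0)$, so $h_\delta$ and $h_{\delta'}$ agree on $g(\delta)+1$.
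\end{proof}

\subsection{Walks on ordinals}

We need only one fact from the theory of walks. It holds for every regular $\lambda$ and $\kappa=\lambda^+$.

\begin{fact}[Todorcevic, {\cite[\S9.1]{Walks}}]\label{rho}
  There is a function $\rho:[\kappa]^2\rightarrow\lambda$ such that:
  \begin{enumerate}
    \item $\rho(\xi,\alpha)\le\max\{\rho(\xi,\delta),\rho(\delta,\alpha)\}$ whenever $\xi<\delta<\alpha<\kappa$;
    \item $\rho(\xi,\delta)\le\max\{\rho(\xi,\alpha),\rho(\delta,\alpha)\}$ whenever $\xi<\delta<\alpha<\kappa$;
    \item $|\{\xi<\alpha\mid\rho(\xi,\alpha)\le i\}|<\lambda$ for all $\alpha<\kappa$ and $i<\lambda$.
  \end{enumerate}
\end{fact}

Set $\rho(\alpha,\alpha):=0$. For $\alpha<\kappa$ and $i<\lambda$, let
\[
  F_i(\alpha):=\{\xi\le\alpha\mid\rho(\xi,\alpha)<i\}.
\]
This set has size less than $\lambda$, and its largest element is $\alpha$ if $i>0$. Because the inequality in the definition is strict,
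$F_i(\alpha)=\bigcup_{j<i}F_{j+1}(\alpha)$. Clauses (1) and (2) of Fact~\ref{rho} give
\begin{equation}\label{coherence}
  \delta\in F_i(\alpha)\quad\Longrightarrow\quad F_i(\delta)=F_i(\alpha)\cap(\delta+1).\tag{$*$}
\end{equation}

\begin{lemma}\label{isomorphism}
  Let $u$ be a system, and let $\langle\alpha_\delta\mid\delta<\kappa\rangle$ be a sequence with $\delta\le\alpha_\delta<\kappa$ for all $\delta$.
  Then, for almost all pairs $(\delta,\delta')$, writing $i:=i(\delta,\delta')$, there is an order-isomorphism
  $\pi:F_i(\alpha_\delta)\rightarrow F_i(\alpha_{\delta'})$ such that:
  \begin{enumerate}
    \item $\delta\in F_i(\alpha_\delta)$ and $\pi(\delta)=\delta'$;
    \item $\pi$ maps $F_j(\alpha_\delta)$ onto $F_j(\alpha_{\delta'})$ for every $j\le i$;
    \item $u_\xi\restriction i=u_{\pi(\xi)}\restriction i$ for every $\xi\in F_i(\alpha_\delta)$.
  \end{enumerate}
\end{lemma}

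\begin{proof}
  Let $\epsilon(\xi,\delta)$ be $1$ if $\xi=\delta$, and $0$ otherwise. For $\delta<\kappa$ and $j<\lambda$, let $f_\delta(j)$ list the triples
  \[
    \big(\rho(\xi,\alpha_\delta),\ \epsilon(\xi,\delta),\ u_\xi\restriction(j+1)\big)
  \]
  as $\xi$ runs through $F_{j+1}(\alpha_\delta)$ in increasing order. The list is indexed by the order type of $F_{j+1}(\alpha_\delta)$,
  so it belongs to $H_\lambda$. By Lemma~\ref{filter}, almost all pairs $(\delta,\delta')$ are $f$-close and satisfy $\rho(\delta,\alpha_\delta)<i(\delta,\delta')$.
  Fix such a pair, and let $i:=i(\delta,\delta')$.

  For each $j<i$, we have $f_\delta(j)=f_{\delta'}(j)$. So there is an order-isomorphism
  $\pi_j:F_{j+1}(\alpha_\delta)\rightarrow F_{j+1}(\alpha_{\delta'})$, and it preserves the displayed triples.
  If $j'<j$, then preservation of the first entries shows that $\pi_j$ maps $F_{j'+1}(\alpha_\delta)$ onto $F_{j'+1}(\alpha_{\delta'})$.
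  Isomorphisms between well-orders are unique, so $\pi_j$ extends $\pi_{j'}$. Hence $\pi:=\bigcup_{j<i}\pi_j$ is an order-isomorphism
  from $F_i(\alpha_\delta)$ onto $F_i(\alpha_{\delta'})$ satisfying (2).

  Clause (1) follows from $\rho(\delta,\alpha_\delta)<i$ and preservation of the second entries. For (3), let $\xi\in F_i(\alpha_\delta)$.
  Preservation of the third entries gives $u_\xi\restriction(j+1)=u_{\pi(\xi)}\restriction(j+1)$ for all $j$ with $\rho(\xi,\alpha_\delta)\le j<i$.
  Therefore $u_\xi\restriction i=u_{\pi(\xi)}\restriction i$.
\end{proof}

\subsection{The associated ideal}

\begin{defn}\label{def_gamma}
  Let $(\delta,\delta')\in[\kappa]^2$ and $i:=i(\delta,\delta')$. If $i>0$ and there is an order-isomorphism $\pi:F_i(\delta)\rightarrow F_i(\delta')$, put
  \[
    \gamma(\delta,\delta'):=\min\{\xi\in F_i(\delta)\mid h_\xi\restriction(i+1)\neq h_{\pi(\xi)}\restriction(i+1)\}.
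  \]
  The set on the right contains $\delta$, since $\pi(\delta)=\delta'$. In all other cases, put $\gamma(\delta,\delta'):=0$. Finally, let
  \[
    \mathcal I:=\{S\s\kappa\mid\gamma(\delta,\delta')\notin S\text{ for almost all pairs }(\delta,\delta')\}.
  \]
\end{defn}

Note that $S$ is $\mathcal I$-positive if and only if every member of $\mathcal D$ contains a pair whose image under $\gamma$ lies in $S$.

\begin{lemma}\label{uniform}
  $\mathcal I$ is a $\lambda$-complete ideal on $\kappa$ that contains all bounded sets.
\end{lemma}

\begin{proof}
  By Lemma~\ref{filter}(1), $\mathcal I$ is a $\lambda$-complete ideal. Let $\eta<\kappa$. Choose $g:\kappa\rightarrow\lambda$ that maps $\eta$ injectively into
  $\lambda\setminus\{0\}$ and is $0$ elsewhere. Let $u_\xi$ be the constant function with value $g(\xi)$, and apply Lemma~\ref{isomorphism}
  to $u$, with $\alpha_\delta:=\delta$.

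  For almost all pairs $(\delta,\delta')$, we find that $i:=i(\delta,\delta')$ is positive and that there is an order-isomorphism
  $\pi:F_i(\delta)\rightarrow F_i(\delta')$ preserving $g$. Such a $\pi$ fixes every element of $F_i(\delta)\cap\eta$,
  so $\gamma(\delta,\delta')\ge\eta$. Thus $\eta\in\mathcal I$.
\end{proof}

\subsection{The construction}

\begin{thm}\label{main}
  If $\kappa$ can be partitioned into $\theta$-many $\mathcal I$-positive sets, then $\Sp(\lambda,\theta)$ holds.
\end{thm}

\begin{proof}
  Fix $\ell:\kappa\rightarrow\theta$ such that $\ell^{-1}\{\tau\}$ is $\mathcal I$-positive for every $\tau<\theta$,
  and fix an injection $e:H_\lambda\rightarrow\lambda$.
  For $\alpha<\kappa$ and $i<\lambda$, let the \emph{block} $B_i(\alpha)$ be the concatenation of the two-term sequences
  \[
    \big\langle\ell(\xi),\ e(h_\xi\restriction(i+1))\big\rangle
  \]
  as $\xi$ runs through $F_i(\alpha)$ in increasing order. Let $x_\alpha$ be the concatenation of $\langle B_i(\alpha)\mid i<\lambda\rangle$.
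  All blocks have length less than $\lambda$, and only $B_0(\alpha)$ is empty. As $\lambda$ is regular, $x_\alpha\in{}^\lambda\lambda$.

  Put $X:=\{x_\alpha\mid\alpha<\kappa\}$. For $t\in{}^{<\lambda}\lambda$, let $c(t)$ be the last term of $t$ if there is one
  and it is less than $\theta$. Otherwise, let $c(t):=0$.

  \begin{claim}
    The map $\alpha\mapsto x_\alpha$ is injective, so $X$ is large.
  \end{claim}

  \begin{proof}
    The terms of $x_\alpha$ in odd positions are $e$-codes of functions. Those belonging to $B_i(\alpha)$ are exactly the ones that code a function with domain $i+1$.
    For $i>0$, the last of these codes $h_\alpha\restriction(i+1)$. So $x_\alpha$ determines $h_\alpha$, which determines $\alpha$.
  \end{proof}

  Now let $0<\sigma<\lambda$ and $\tau<\theta$, and let $\mathcal A\s{}^\sigma X$ be a large, pairwise disjoint family.
  For each $\delta<\kappa$, at most $\lambda$ members of $\mathcal A$ have a term in $\{x_\alpha\mid\alpha<\delta\}$. We may therefore choose
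  \[
    a_\delta=\langle x_{\alpha^\zeta_\delta}\mid\zeta<\sigma\rangle\in\mathcal A
    \quad\text{with }\alpha^\zeta_\delta\ge\delta\text{ for all }\zeta<\sigma.
  \]
  Define a system $u$ by $u_\xi(j):=(\ell(\xi),h_\xi(j))$. For each $\zeta<\sigma$, apply Lemma~\ref{isomorphism} to $u$ and
  $\langle\alpha^\zeta_\delta\mid\delta<\kappa\rangle$. Since $\mathcal D$ is $\lambda$-complete, almost all pairs satisfy all $\sigma$ of the conclusions.
  Since $\ell^{-1}\{\tau\}$ is $\mathcal I$-positive, we can fix such a pair $(\delta,\delta')$ for which $\gamma^*:=\gamma(\delta,\delta')$ satisfies $\ell(\gamma^*)=\tau$.

  Let $i:=i(\delta,\delta')$, and let $\pi^\zeta:F_i(\alpha^\zeta_\delta)\rightarrow F_i(\alpha^\zeta_{\delta'})$ $(\zeta<\sigma)$ be the isomorphisms obtained.
  By Lemma~\ref{isomorphism}(1), we have $i>0$. By the same clause and \eqref{coherence}, $F_i(\delta)$ is an initial segment of $F_i(\alpha^\zeta_\delta)$,
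  and $\pi^\zeta$ maps it onto $F_i(\delta')$. Thus every $\pi^\zeta$ extends the unique order-isomorphism $\pi:F_i(\delta)\rightarrow F_i(\delta')$,
  which is the map used in Definition~\ref{def_gamma}. Put
  \[
    v:=e(h_{\gamma^*}\restriction(i+1))\quad\text{and}\quad w:=e(h_{\pi(\gamma^*)}\restriction(i+1)).
  \]
  These two ordinals are distinct, and they do not depend on $\zeta$.

  \begin{claim}
    For every $\zeta<\sigma$, there is $t\in{}^{<\lambda}\lambda$ with last term $\tau$ such that
    $a_\delta(\zeta)$ extends $t{}^\smallfrown\langle v\rangle$ and $a_{\delta'}(\zeta)$ extends $t{}^\smallfrown\langle w\rangle$.
  \end{claim}

  \begin{proof}
    Write $\alpha:=\alpha^\zeta_\delta$ and $\beta:=\alpha^\zeta_{\delta'}$. By Lemma~\ref{isomorphism}(3) and $i>0$, every $\xi\in F_i(\alpha)$ satisfies
    \[
      \ell(\xi)=\ell(\pi^\zeta(\xi))\quad\text{and}\quad h_\xi\restriction i=h_{\pi^\zeta(\xi)}\restriction i.
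    \]
    Together with Lemma~\ref{isomorphism}(2), this gives $B_j(\alpha)=B_j(\beta)$ for all $j<i$.

    Next, compare $B_i(\alpha)$ with $B_i(\beta)$. The two terms contributed by $\xi$ to the former occupy the same positions
    as the two terms contributed by $\pi^\zeta(\xi)$ to the latter. If $\xi\in F_i(\alpha)\cap\gamma^*$, then $\xi\in F_i(\delta)$ and $\pi^\zeta(\xi)=\pi(\xi)$,
    so the two contributions are equal by the minimality of $\gamma^*$. For $\xi=\gamma^*$, they are $\langle\tau,v\rangle$ and $\langle\tau,w\rangle$.
    Hence $t:=x_\alpha\wedge x_\beta$ is as required.
  \end{proof}

  It follows that $c(a_\delta(\zeta)\wedge a_{\delta'}(\zeta))=\tau$ for all $\zeta<\sigma$.
  Let $(a,b):=(a_\delta,a_{\delta'})$ if $v<w$, and let $(a,b):=(a_{\delta'},a_\delta)$ otherwise.
  Then also $a(\zeta)\lex b(\zeta)$ for all $\zeta<\sigma$, which completes the proof.
\end{proof}

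\begin{cor}\label{main_cor}
  \begin{enumerate}
    \item $\Sp(\lambda,1)$ holds.
    \item If there is no uniform $\lambda$-complete ultrafilter on $\lambda^+$, then $\Sp(\lambda,\omega)$ holds.
      This is the case whenever $\lambda$ is not measurable.
    \item If $\lambda$ does not carry a saturated ideal, then $\Sp(\lambda,\lambda)$ holds.
      This is the case whenever $\lambda$ is a successor cardinal.
  \end{enumerate}
\end{cor}

\begin{proof}
  By Lemma~\ref{uniform}, we may apply Lemma~\ref{ideals} to $\mathcal I$, and then Theorem~\ref{main} gives the three instances of $\Sp$.
  For the second sentence of (2), recall that the completeness of a nonprincipal countably complete ultrafilter is a measurable cardinal.
  For a uniform $\lambda$-complete ultrafilter on $\lambda^+$, that cardinal can only be $\lambda$.
  The second sentence of (3) is Ulam's theorem.
\end{proof}

\section{Concluding remarks}\label{concluding}

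\begin{enumerate}
  \item In the proof of $\Sp(\lambda,1)$, the uncountability of $\lambda$ is used exactly once, through the equality $\lambda^{\aleph_0}=\lambda$ in Lemma~\ref{minimal}.
    Some such use is necessary, since the proof of Theorem~\ref{oga} shows that $\Sp(\omega,1)$ fails under $\oga_\omega$.
  \item We have not proved $\pr_1(\lambda^+,\lambda^+,2,\lambda)$. A coloring of pairs that depends only on meets cannot witness it, because
    such a coloring is constant on the product of any two disjoint basic open sets. Does $\ch$ imply $\pr_1(\aleph_2,\aleph_2,2,\aleph_1)$?
  \item By Corollary~\ref{main_cor} and Theorem~\ref{powers}, if the $\lambda^+$-chain condition is productive for $\lambda$-closed posets,
    where $\lambda=\lambda^{<\lambda}$ is uncountable, then there is a uniform $\lambda$-complete ultrafilter on $\lambda^+$.
    Can such productivity hold at a supercompact $\lambda$?
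  \item Theorem~C(2) concerns order-isomorphisms. It does not decide whether, for uncountable $\lambda$, all subsets of ${}^\lambda\lambda$
    that meet every basic open set in exactly $\lambda^+$ points can be homeomorphic.
\end{enumerate}

\end{document}
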